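# Positive power-bounded operators, and one-sided weights in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a positive operator, power bounded on every $L^p[0,1]$ with $1<p<\infty$, whose ergodic averages diverge almost everywhere. The same method gives a positive bounded analytic semigroup on $L^p$ without maximal regularity. We then determine when the one-sided Muckenhoupt condition $A_p^+$ governs the one-sided maximal operator in $\mathbb R^d$. It characterizes weak type $(p,p)$ exactly when $d\le3$, and strong type exactly when $d=1$. In every dimension, $A_r^+$ implies the maximal and $q$-variation inequalities on $L^p(w)$ for all $p>r$ and $q>2$.

## 1. Introduction

Throughout, $1<p<\infty$ and $p'=p/(p-1)$.

Ma, Torrea and Xu [MTX] proved that for $q>2$ the $q$-variation of the one-sided averages on the line is bounded on $L^p(w)$ if and only if $w\in A_p^+$. They left the extension to higher dimensions open. They also deduced a variational ergodic theorem for mean bounded positive operators with positive inverse. That result belongs to an older problem: do positivity and mean boundedness alone imply the pointwise ergodic theorem? We address both questions.

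### 1.1. Positive operators

Put $M_n(T)=\frac1n\sum_{k<n}T^k$. An operator $T$ is *mean bounded* if $\sup_n\|M_n(T)\|<\infty$. The maximal and pointwise ergodic theorems on $L^p$ hold for positive contractions (Akcoglu [Ak]) and for positive mean bounded operators with positive inverse (Martín-Reyes and de la Torre [MT1]). They can fail for power-bounded operators that are not positive [As].

Brunel [B1] published a proof for all positive mean bounded operators. Sato found it to be flawed (see [B2]), and Lootgieter [Lo] disproved the theorem on which the repair in [B2] rests. Lootgieter's operator is not mean bounded. To our knowledge Brunel's statement itself has remained undecided. We show that it is false.

**Theorem A.** *For every $\varepsilon>0$ there is a positive linear operator $T$, acting on all the spaces $L^p[0,1]$, $1<p<\infty$, such that:*

1. *$\sup_{n\ge0}\|T^n\|_{p\to p}\le1+\varepsilon pp'$;*
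2. *on each $L^p$, $T$ is invertible and satisfies the Ritt condition $\sup_{|z|>1}|z-1|\,\|(z-T)^{-1}\|<\infty$;*
3. *$\limsup_n M_n(T)1=\infty$ almost everywhere.*

There is a parallel question for semigroups on a space $Y$. An operator $G$ has *maximal regularity* if the solution of $u'+Gu=f$, $u(0)=0$, satisfies $Gu\in L^2(0,1;Y)$ whenever $f\in L^2(0,1;Y)$. Weis [We] proved this when $e^{-tG}$ is a bounded analytic semigroup of positive contractions on $L^p$. Kalton and Lancien [KL] showed that analyticity alone is not enough. Fackler [Fa] found positive counterexamples on $\ell^p(\ell^q)$ for $p\ne q$, which leaves the case of $L^p$.

**Theorem B.** *For every $\varepsilon>0$ there is a positive $C_0$-semigroup $e^{-tG}$ acting on all $L^p(\mathbb R)$, $1<p<\infty$, which is bounded analytic of angle $\pi/2$ and satisfies $\sup_{t>0}\|e^{-tG}\|_{p\to p}\le1+\varepsilon pp'$. The operator $G$ fails maximal regularity for every $p\neq2$. For no $p$ does it have bounded imaginary powers, or a bounded $H^\infty$-calculus.*

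### 1.2. One-sided weights

Let $Q^+_{x,h}=x+[0,h)^d$ and $Q^-_{x,h}=x+[-h,0)^d$. Define
$$\mathcal A_hf(x)=h^{-d}\int_{Q^+_{x,h}}f,\qquad M^+f=\sup_{h>0}\mathcal A_h|f|,$$
$$V_qf=\sup_{0<h_0<h_1<\cdots}\Big(\sum_j|\mathcal A_{h_{j+1}}f-\mathcal A_{h_j}f|^q\Big)^{1/q}.$$
A weight is a locally integrable function $w>0$. Put $\sigma=w^{1-p'}$. We write $w\in A_p^+$ if
$$[w]_p=\sup_{x,h}\,h^{-dp}\,w(Q^-_{x,h})\,\sigma(Q^+_{x,h})^{p-1}<\infty .$$
This condition is necessary for the weak type $(p,p)$ of $M^+$, as one sees by testing on $\min(\sigma,n)\chi_{Q^+_{x,h}}$. It is also necessary for $V_q$, since $M^+f\le V_qf$ for $0\le f\in L^1$.

The best previous results on sufficiency are as follows.

- For $d=1$, $A_p^+$ gives strong type for $M^+$ (Sawyer [S2]) and for $V_q$ [MTX].
- For $d=2$, it gives weak type for $M^+$ (Forzani, Martín-Reyes and Ombrosi [FMO]). Strong type remained an open problem; see [LO].
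- In all dimensions there are results for smaller operators, whose cubes are separated from the point $x$ [O, LO, Be].
- For $d\ge3$ the *two-weight* weak-type characterization fails (Wang [Wa]). Wang also reports a one-weight counterexample of Nazarov and Ombrosi for $p=1$, $d=3$.

We settle the one-weight sufficiency problem for all $p>1$ and all $d$. In spite of the last item, dimension three falls on the positive side.

**Theorem C.** *Let $1<p<\infty$.*

1. *For $d=3$, $M^+$ maps $L^p(w)$ to $L^{p,\infty}(w)$ if and only if $w\in A_p^+$.*
2. *For each $d\ge4$ there is $w\in A_p^+$ for which not even $\mathcal A_1$ maps $L^p(w)$ boundedly to $L^{p,\infty}(w)$.*
3. *For each $d\ge2$ there is $w\in A_p^+$ for which $M^+$ is unbounded on $L^p(w)$. This weight lies in no $A_r^+$ with $r<p$.*

So the literal extension of the theorem of [MTX] is false for $d\geq2$. The following extension is true.

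**Theorem D.** *Let $d\ge1$, $1<r<p$, $2<q<\infty$ and $w\in A_r^+$. Then $M^+$ and $V_q$ are bounded on $L^p(w)$.*

Thus $V_q$ is bounded for $p$ above $\inf\{r:w\in A_r^+\}$ and unbounded below it. For $d=1$ this recovers the strong-type theorem of [MTX], because there $A_p^+=\bigcup_{r<p}A_r^+$. For $d\ge2$ we do not characterize strong type at the critical exponent itself.

## 2. Positive operators

Let $E$ be an $L^p$-space, let $J$ be $\{1,\dots,N\}$ or $\{1,2,\dots\}$, and let $Y=\ell^p(J;E)\oplus_p\ell^p(J;E)$. For $i>j$ let $K_{ij}$ be a positive operator on $E$ with $\|K_{ij}\|\le\gamma/(i-j)$. For a scalar sequence $a$ with $\operatorname{var}a=\sum_k|a_k-a_{k+1}|<\infty$, define
$$\Phi(a)(g,f)=(ag+C(a)f,\ af),\qquad (C(a)f)_i=\sum_{j<i}(a_j-a_i)K_{ij}f_j .$$
The triangular form recalls Foguel's example [Fo], and multipliers of bounded variation are also used in [KL, Fa]. The point here is that the corners of the matrix $K$ are bounded although $K$ need not be, and a supremum over time recovers all of $K$.

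**Lemma 1.** *$\Phi$ is a unital algebra homomorphism. If $a$ is nonnegative and nonincreasing, then $\Phi(a)$ is positive. Moreover $\|\Phi(a)\|\le\|a\|_\infty+\gamma pp'\operatorname{var}a$.*

*Proof.* The identity $C(ab)=aC(b)+C(a)b$ gives multiplicativity, and positivity is clear. We have $C(a)=\sum_k(a_k-a_{k+1})C_k$, where $C_k$ has entries $K_{ij}$ for $j\le k<i$ and zero otherwise. By Hilbert's inequality [HLP, Theorem 323], the matrix $(1/(m+n+1))_{m,n\ge0}$ has norm at most $\pi/\sin(\pi/p)\le pp'$ on $\ell^p$. Since $i-j=(i-k-1)+(k-j)+1$, it follows that $\|C_k\|\le\gamma pp'$. ∎

### Proof of Theorem A

Fix $0<\gamma\le\min(\varepsilon/2,1/8)$ with $1/\gamma$ an integer. For $m\ge1$ let $N_m=2^{8^m}$. Give $S_m=\{m\}\times\{1,2\}\times\{1,\dots,N_m\}$ the uniform measure of total mass $2^{-m}$. The probability space $X=(\bigcup_mS_m)\times[0,1]$ is isomorphic to $[0,1]$, and we work on it.

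**The blocks.** On $S_m\times[0,1]$ apply Lemma 1 with
$$E=L^p[0,1],\qquad K_{ij}=\frac{\gamma}{i-j}I,\qquad a_i=1-\delta_i,\qquad\delta_i=\gamma16^{\,i-N_m}.$$
Let $T_0$ be the direct sum of these operators $\Phi(a)$. It is positive, and $\|T_0^n\|\le1+\gamma pp'$ for $n\ge0$.

Given $m$ and $i$, put $n=4/\delta_i$. On the $m$-th block $M_n(T_0)=\Phi(b)$, where $b_j=\frac1n\sum_{k<n}a_j^k$. We have $b_i\le1/(n\delta_i)=1/4$, while $b_j\ge1-n\delta_j\ge3/4$ for $j<i$. Hence
$$M_n(T_0)1\,(m,1,i,y)\ge\frac\gamma2\sum_{j<i}\frac1{i-j}\ge\frac\gamma2\log i. \tag{1}$$

**Spreading the large values.** Define $\beta:L^p(X)\to L^p[0,1]$ by
$$\beta F(y)=\sum_m4^{-m}\int_0^1F(m,1,\lceil N_my\rceil,t)\,dt .$$
The $m$-th term has norm at most $4^{-m}2^{(m+1)/p}$, so $\|\beta\|\le2$.

Define $\alpha:L^p[0,1]\to L^p(X)$ by $\alpha h(s,y)=c_mh(y)$ for $s\in S_m$. Each block of $T_0$ acts in the variable $s$ by a finite matrix with eigenvalues in $(0,1)$. We can therefore choose numbers $c_m>0$, independent of $p$, so small that
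$$\sum_{n\ge-1}\|T_0^n\alpha\|\le\sum_mc_m\sum_{n\ge-1}\|T_0^n1\|_{L^\infty(S_m\times[0,1])}\le\gamma. \tag{2}$$
Set $T=T_0+\alpha\beta$. This operator is positive.

*Property 1.* We have $T^n=T_0^n+\sum_{k<n}T_0^k\alpha\beta\,T^{n-1-k}$. By (2) and induction,
$$\|T^n\|\le\frac{1+\gamma pp'}{1-2\gamma}\le1+2\gamma pp',$$
where the last step uses $pp'\ge4$.

*Property 2.* If $|z|>1$ and $0\le t\le1$, then $3|z-t|\ge|z-1|+1-t$. So $t\mapsto(z-t)^{-1}$ has supremum and variation $O(1/|z-1|)$ on $[0,1]$. By Lemma 1, $T_0$ satisfies the Ritt condition. Lemma 1 applied to $1/a$ shows that $T_0$ is invertible.

For $|z|>1$ and for $z=0$, (2) gives $\|(z-T_0)^{-1}\alpha\beta\|\le1/4$. Both properties pass to $T$ through the identity
$$z-T=(z-T_0)\big(I-(z-T_0)^{-1}\alpha\beta\big).$$

*Property 3.* Positivity gives $T^{k+1}\ge\alpha\beta T_0^k$. Hence $M_{n+1}(T)1\ge\frac12\alpha\beta M_n(T_0)1$. For $y>0$, apply (1) with $i=\lceil N_my\rceil$:
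$$\sup_n\,\beta M_n(T_0)1\,(y)\ge\sup_m\frac\gamma2\,4^{-m}\log(N_my)=\infty .$$
Since every $c_m$ is positive, $\sup_nM_n(T)1=\infty$ almost everywhere on $X$. Each single average is finite almost everywhere, so the upper limit is infinite. ∎

### Proof of Theorem B

Take $J=\{1,2,\dots\}$, $E=L^p(\mathbb R)$, $\tau g(y)=g(y-1)$ and
$$K_{ij}=\frac{\varepsilon}{i-j}\,\tau^{\lfloor\log_2(i-j)\rfloor}.$$
The measure space underlying $Y$ is isomorphic to $\mathbb R$. For $\operatorname{Re}z>0$ put $T_z=\Phi((e^{-z2^j})_j)$. This sequence is holomorphic in $z$ with values in $\ell^1$, and its variation is at most $|z|/\operatorname{Re}z$.

Lemma 1 gives the semigroup law, analyticity, boundedness on subsectors, and positivity and the stated bound for real $z$. It also gives $\|T_t\|\le Ce^{-2t}$. Strong continuity at $0$ holds on finitely supported sequences by dominated convergence, and hence on all of $Y$. Let $-G$ be the generator.

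**Maximal regularity.** By Weis's theorem [We], maximal regularity implies that $\{T_t:0<t\le1\}$ is $R$-bounded. On $L^p$ this means
$$\Big\|\Big(\sum_k|T_{t_k}F_k|^2\Big)^{1/2}\Big\|_p\le C\Big\|\Big(\sum_k|F_k|^2\Big)^{1/2}\Big\|_p \tag{3}$$
for all finite families $t_k\in(0,1]$ and $F_k\in Y$.

Let $g_1,\dots,g_m\in E$ be nonnegative and let $N=2^{m+2}$. For each $l\le m$, partition $\{1,\dots,N\}$ into intervals $I$ of $2^{l-1}$ integers. Put $I'=I+3\cdot2^{l-1}$ and $t_I=2^{-\max I}$. For $j\in I$ and $i\in I'$,
$$2^l<i-j<2^{l+1},\qquad e^{-t_I2^j}-e^{-t_I2^i}\ge e^{-1}-e^{-2}>1/5 .$$
So the first component of $T_{t_I}(0,\chi_I\otimes g_l)$ is at least $\frac{\varepsilon}{20}\chi_{I'}\otimes\tau^lg_l$. For each $l$ the intervals $I'$ cover the integers in $(N/2,N]$. Applying (3) to all pairs $(l,I)$ gives
$$\Big\|\Big(\sum_l|\tau^lg_l|^2\Big)^{1/2}\Big\|_p\le C'\Big\|\Big(\sum_l|g_l|^2\Big)^{1/2}\Big\|_p .$$
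The choice $g_l=\chi_{[0,1)}$ gives $m^{1/p}\le C'm^{1/2}$. The choice $g_l=\tau^{-l}\chi_{[0,1)}$ gives $m^{1/2}\le C'm^{1/p}$. Since $m$ is arbitrary, $p=2$.

**Imaginary powers.** For $\operatorname{Re}\zeta>0$,
$$G^{-\zeta}=\Gamma(\zeta)^{-1}\int_0^\infty t^{\zeta-1}T_t\,dt=\Phi((2^{-j\zeta})_j).$$
In particular $G^{-\delta}$ is bounded uniformly in $\delta>0$. Suppose $G$ has bounded imaginary powers. Taking $\operatorname{Im}\zeta=\pi/\log2$, we find that $\Phi(((-1)^j2^{-j\delta})_j)$ is bounded uniformly in $\delta>0$.

Apply this operator to $(0,f)$, where $f_j=\chi_{[0,2N]}$ for even $j\le N$ and $f_j=0$ otherwise. For odd $i\in(N/2,N]$, the $i$-th entry of the first component tends, as $\delta\to0$, to $2\sum_{j<i}K_{ij}f_j$. This is at least $c\varepsilon\log N$ on $[N,2N]$. The uniform bound is therefore at least $c'\varepsilon\log N$ for every $N$, a contradiction. A bounded $H^\infty$-calculus would imply bounded imaginary powers. ∎

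## 3. Tools for one-sided weights

Cubes have sides parallel to the axes. We write $\ell(Q)$ for the side length, $KQ$ for the concentric dilate, and $\langle f\rangle_Q$ for the average. Let $\mathbf e=(1,\dots,1)$ and $\vec Q=Q+2\ell(Q)\mathbf e$. Let $Q^*$ be the cube with the same lower corner as $Q$ and twice its side. Inequalities between points are coordinatewise. Constants depend only on $d$, the exponents, and an upper bound for the weight constant.

If a cube of side $\ell$ is divided into $n^d$ equal cells, a *chain* is a maximal sequence of cells, each obtained from the previous one by translation by $(\ell/n)\mathbf e$. There are at most $dn^{d-1}$ chains.

For a constant $c>0$, the definition gives $[\max(w,c)]_p\le[w]_p+1$ and $[\min(w,c)]_p\le2^{p-1}([w]_p+1)$. By Fatou's lemma it suffices to prove our inequalities for bounded compactly supported $f$, and for truncations of $w$ with uniform constants. **In Sections 3–5 we assume that $w\in A_p^+$ is bounded above and below.**

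Hölder's inequality gives, for $f\ge0$ and $E\subset Q^+_{x,h}$,
$$w(Q^-_{x,h})\Big(h^{-d}\int_Ef\Big)^p\le[w]_p\int_Ef^pw. \tag{4}$$
In particular,
$$w(Q^*)\le C(|Q|/|E|)^p\,w(E)\qquad\text{for }E\subset\vec Q. \tag{5}$$

A family $\mathcal F$ of dyadic cubes is *$\Lambda$-packed* if $\sum_{Q\in\mathcal F,\,Q\subset P}|Q|\le\Lambda|P|$ for every cube $P$. Disjoint families are $1$-packed.

Lemma 2 adapts standard facts on Carleson families. Lemma 3 is essentially Ombrosi's theorem [O], and Lemma 4 is close to results in [LO, Be]. We include proofs.

**Lemma 2.** *(a) Suppose that for each $Q\in\mathcal F$ there is a cube $H_Q\subset KQ$ with $\ell(H_Q)\ge\ell(Q)$ that contains no member of $\mathcal F$ smaller than $Q$. Then $\mathcal F$ is $C(K,d)$-packed.*

*(b) Fix $m\in\{2,3\}^d$ and put $Q^m=Q+\ell(Q)m$. Let $\mathcal F$ be finite and $\Lambda$-packed. Let $g\ge0$ be locally integrable, with $\int_{Q^m}g\ge|Q|$ for all $Q\in\mathcal F$. Then there are disjoint sets $E_Q\subset Q^m$ with $\int_{E_Q}g=|Q|/(4^d\Lambda)$.*

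*Proof.* (a) If $\frac12H_Q$ meets $\frac12H_{Q'}$ and $4K\ell(Q')<\ell(Q)$, then $Q'\subset KQ'\subset H_Q$, which is excluded. So the cubes $\frac12H_Q$ have bounded overlap. They lie in $KP$ when $Q\subset P$.

(b) Choose the sets in order of increasing $\ell(Q)$. If an earlier $Q'$ has $(Q')^m\cap Q^m\ne\emptyset$, then $Q'$ lies in the cube of side $4\ell(Q)$ with the same lower corner as $Q$. These cubes $Q'$, together with $Q$, have total volume at most $4^d\Lambda|Q|$. The total mass they require is thus at most $|Q|\le\int_{Q^m}g$, so $E_Q$ can be chosen. ∎

Put $N_mf(x)=\sup_{Q\ni x}\langle|f|\rangle_{Q^m}$, the supremum being over dyadic cubes. Write $N=N_{2\mathbf e}$.

**Lemma 3.** *Let $r>1$. If $\langle w\rangle_Q\langle w^{1-r'}\rangle_{Q^m}^{r-1}\le A$ for all dyadic $Q$, then $N_m:L^r(w)\to L^{r,\infty}(w)$ has norm at most $4^dA^{1/r}$.*

*Proof.* Take finitely many cubes with $\langle|f|\rangle_{Q^m}>\lambda$ and keep the maximal ones. Lemma 2(b) gives disjoint $E_Q\subset Q^m$ with $\int_{E_Q}|f|=4^{-d}\lambda|Q|$. By Hölder's inequality, $w(Q)\le4^{dr}A\lambda^{-r}\int_{E_Q}|f|^rw$. Sum over $Q$. ∎

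**Lemma 4.** *There are $\delta>0$ and $s\in(1,p)$ with the following properties.*

*(a) Let $\mathcal F$ be $\Lambda$-packed. Suppose that for each $Q\in\mathcal F$ we have $B_Q\subset Q$ with $|B_Q|\le\epsilon|Q|$, and $|\vec Q\cap\Omega|\ge|Q|/2$. Then $\sum_Qw(B_Q)\le C_\Lambda\epsilon^\delta w(\Omega)$.*

*(b) The operator $f\mapsto(N|f|^s)^{1/s}$ is bounded on $L^p(w)$.*

*Proof.* We first show that for some $\eta\in(0,1)$ and all cubes $Q$,
$$\langle w^{1+\eta}\rangle_Q\le C\langle w\rangle_{Q^*}^{1+\eta}. \tag{6}$$
Let $X$ be the best constant in (6). It is finite because $w$ is bounded above and below. By translation and dilation we may take $Q=[0,1)^d$. Put $Q'=[0,3/2)^d$ and $\lambda_0=2\cdot8^d\langle w\rangle_{Q^*}$.

For $\lambda\ge\lambda_0$, consider the maximal dyadic $R\subset Q$ with $\ell(R)\le1/4$ and $|\vec R\cap\{w>\lambda\}|>|R|/2$. By the density theorem they cover almost all of $Q\cap\{w>\lambda\}$. By Chebyshev's inequality none has side $1/4$.

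Thus $w\le\lambda$ on at least half of $\vec P$, where $P$ is the parent of $R$. By (5), $w(R)\le C\lambda|R|$. Since $\vec R\subset Q'$, Lemma 2(b) gives $\sum|R|\le C|Q'\cap\{w>\lambda\}|$. Hence
$$w(Q\cap\{w>\lambda\})\le C\lambda\,|Q'\cap\{w>\lambda\}|.$$
Integrating against $\eta\lambda^{\eta-1}d\lambda$ gives
$$\int_Qw^{1+\eta}\le\lambda_0^\eta w(Q)+C\eta\int_{Q'}w^{1+\eta}.$$
The cube $Q'$ is a union of $3^d$ cubes $P$ of side $1/2$, each with $P^*\subset Q^*$. Therefore $X\le C+C\eta X$, and (6) follows for small $\eta$.

(a) By (6) and Hölder's inequality, $w(B_Q)\le C\epsilon^\delta w(Q^*)$ with $\delta=\eta/(1+\eta)$. For a finite subfamily, Lemma 2(b) with $g=2\chi_\Omega$ gives disjoint subsets of the sets $\vec Q\cap\Omega$, of measure $c_\Lambda|Q|$. Apply (5) and sum.

(b) The weight $\sigma(-x)$ belongs to $A_{p'}^+$. So (6), with a possibly different $\eta$, gives
$$\langle\sigma^{1+\eta}\rangle_{\vec Q}\le C\langle\sigma\rangle_{Q^+_{z,2\ell(Q)}}^{1+\eta},$$
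where $z$ is the upper corner of $Q$. Hence Lemma 3 applies to $N$ with $r-1=(p-1)/(1+\eta)$. Interpolating with $L^\infty$, we see that $N$ is bounded on $L^{p/s}(w)$ for $1<s<p/r$. ∎

## 4. Proof of Theorem D

Note that $A_r^+\subset A_p^+$ by Hölder's inequality.

### 4.1. The maximal operator

Given reals $a<b$, there is a dyadic interval $I\ni a$ with $b\in I+m|I|$ for some $m\in\{2,3\}$. Indeed, take the largest scale at which the intervals containing $a$ and $b$ are neither equal nor adjacent. Then $|I|<b-a$. Applying this in each coordinate gives
$$M^+f\le2^d\sum_{k\in\{1,2,\dots\}^d}\ \sum_{m\in\{2,3\}^d}2^{-|k|}N_{k,m}f,\qquad |k|=k_1+\dots+k_d .$$
Here $N_{k,m}$ is defined like $N_m$, using the dyadic boxes $R$ with sides $2^{n-k_1},\dots,2^{n-k_d}$, $n\in\mathbb Z$. The box $R^m$ is $R$ shifted by $m_i$ side lengths in direction $i$.

If $z$ is the upper corner of $R$, then $R\subset Q^-_{z,2^{n+1}}$ and $R^m\subset Q^+_{z,2^{n+1}}$. These cubes have volume $2^{d+|k|}|R|$. After a diagonal change of variables, Lemma 3 applies with $A=C2^{|k|r}$.

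So $N_{k,m}$ has weak $(r,r)$ norm at most $C2^{|k|}$. Its $L^\infty$ norm is $1$. By the Marcinkiewicz theorem its $L^p(w)$ norm is at most $C2^{|k|r/p}$. The series converges because $r<p$.

### 4.2. A one-sided Fefferman–Stein inequality

Put $F^\sharp(x)=\sup_h\inf_c\langle|F-c|\rangle_{Q^+_{x,h}}$. For $d=1$, inequalities of the following kind are due to Martín-Reyes and de la Torre [MT2].

**Lemma 5.** *If $0\le F\in L^p(\mathbb R^d)$, then $\|F\|_{L^p(w)}\le C\|F^\sharp\|_{L^p(w)}$.*

*Proof.* Let $\Omega=\{F>\lambda\}$ and $Z=\{F^\sharp<\gamma\lambda\}$, where $0<\gamma\le6^{-d}/2$. The maximal dyadic cubes $Q$ with $|\vec Q\cap\Omega|>|Q|/2$ are disjoint and cover almost all of $\Omega$. Fix one, and let $P$ be its parent.

For $x\in Q\cap Z$, the cube $U_x=Q^+_{x,6\ell(Q)}$ contains $\vec P$. So $F\le\lambda$ on a subset of $U_x$ of measure at least $|Q|$. Choose $c$ with $\int_{U_x}|F-c|\le6^d\gamma\lambda|Q|$. Then $c\le3\lambda/2$, and therefore
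$$|U_x\cap\{F>2\lambda\}|\le C\gamma|Q|.$$

Divide $Q$ into $n^d$ cells. In each chain that meets $Z$, choose $x\in Z$ in the first cell meeting $Z$. All later cells of that chain lie in $U_x$. With $n=\lceil\gamma^{-1/d}\rceil$ we obtain
$$|Q\cap Z\cap\{F>2\lambda\}|\le dn^{d-1}(n^{-d}+C\gamma)|Q|\le C\gamma^{1/d}|Q|.$$
Lemma 4(a) now gives
$$w(F>2\lambda)\le C\gamma^{\delta/d}\,w(F>\lambda)+w(F^\sharp\ge\gamma\lambda).$$
Integrate against $\lambda^{p-1}d\lambda$ and take $\gamma$ small. ∎

### 4.3. The variation operator

First, $V_q$ is bounded on unweighted $L^s(\mathbb R^d)$ for $1<s<\infty$ and $q>2$. For $d=1$ this is the theorem of Bourgain [Bo] and of Jones, Kaufman, Rosenblatt and Wierdl [JKRW]; see also [MTX].

For $d>1$ let $\Sigma=\{u\in[0,1]^d:\max_iu_i=1\}$ and $a^u_hf(x)=\int_0^1f(x+h\rho u)\,d\rho$. Writing points of $[0,1]^d$ as $\rho u$ and integrating by parts gives
$$\mathcal A_hf=\int_\Sigma\Big(a_h^uf-(d-1)\int_0^1\rho^{d-1}a^u_{h\rho}f\,d\rho\Big)du .$$
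The bound follows from Minkowski's inequality and the one-dimensional theorem on lines parallel to $u$.

Next, following the strategy of [MTX], we show that for $s>1$ and bounded compactly supported $f$,
$$(V_qf)^\sharp\le C(M^+|f|^s)^{1/s}. \tag{7}$$
By translation and scaling, it suffices to bound the oscillation of $V_qf$ on $[0,1)^d$ when $M^+|f|^s(0)\le1$. Put $f_1=f\chi_{[0,4)^d}$ and $f_2=f-f_1$. The unweighted bound gives $\int_{[0,1)^d}V_qf_1\le C$.

For $y\in[0,1)^d$ let $\phi(h)=\mathcal A_hf_2(y)-\mathcal A_hf_2(0)$. This vanishes for $h\le2$. Let $j\ge1$ and $2^j\le h\le2^{j+1}$. The two averaging cubes lie in $[0,2^{j+2})^d$, and their symmetric difference has measure $O(2^{j(d-1)})$. Hölder's inequality gives $|\phi(h)|\le C2^{-j/s'}$.

The total variation of $\phi$ on $[2^j,2^{j+1}]$ is at most $C2^{-jd}\int_{[0,2^{j+2})^d}|f|\le C$. So its $q$-variation there is at most $C2^{-j/(s'q')}$. Summing over $j$ gives
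$$|V_qf(y)-V_qf_2(0)|\le V_qf_1(y)+C,$$
which proves (7).

Finally, choose $1<s<p/r$. Lemma 5, (7), and Section 4.1 with exponent $p/s$ give $\|V_qf\|_{L^p(w)}\le C\|f\|_{L^p(w)}$. ∎

## 5. Weak type in dimension three

We prove Theorem C(1). Let $W$ be the least constant such that $w(M^+g>\lambda)\le W\lambda^{-p}\int|g|^pw$ for all $g$ and $\lambda>0$. It is finite because $w$ is bounded above and below. Fix $0\le f\in L^p(w)$, and write $\|f\|^p=\int f^pw$ and $\mu(E)=\int_Ef$. It suffices to prove
$$w(M^+f>1)\le\big(\tfrac34W+C\big)\|f\|^p, \tag{8}$$
since then $W\le4C$.

The set $\{M^+f>2\}$ contributes at most $\frac12W\|f\|^p$. Steps 1 and 2 remove two further sets, using the reverse Hölder inequalities for $w$ and for $\sigma$. This is where it matters that there is only one weight. Steps 3 and 4 treat the remainder by a covering argument.

### Step 1. Reduction to one distance from the faces

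Let $\epsilon=1/(6n)$, with $n$ a large integer. Call $x$ *good* if for some $h\ge t>0$,
$$\mu\big\{y\in Q^+_{x,2h}:\ \epsilon t\le\min_i(y_i-x_i)<2t\big\}\ge h^3/2. \tag{9}$$
Let $B$ be the set of points of $\{M^+f>1\}$ that are not good. For $x\in B$ choose $h$ with $\mu(Q^+_{x,h})>h^3$. Then choose $t=t(x)\in(0,h)$ with $\mu(x+[t,h)^3)=h^3/2$. Two facts follow.

- The cube $x+[0,t]^3$ lies in $\Omega=\{M^+f>1/3\}$.
- Every point of $x-[\epsilon t,t]^3$ is good. Indeed, its set in (9) contains $Q^+_{x,h}\setminus(x+[t,h)^3)$.

For dyadic $Q$ let $B_Q=\{x\in B\cap Q:3\ell(Q)\le t(x)<6\ell(Q)\}$, and let $\mathcal F=\{Q:B_Q\ne\emptyset\}$. The first fact gives $\vec Q\subset\Omega$ for $Q\in\mathcal F$. By the second, for $x\in B_Q$ the cube $x-[t/2,t]^3\subset13Q$ misses $B$. So Lemma 2(a) shows that $\mathcal F$ is packed, with an absolute constant.

Divide $Q$ into $n^3$ cells. By the second fact, $B_Q$ cannot meet two cells of one chain that are two or more steps apart. So $B_Q$ lies in a union of cells of total measure at most $36\epsilon|Q|$.

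By Lemma 4(a), $B$ lies in a set of $w$-measure at most $C\epsilon^\delta w(\Omega)\le C\epsilon^\delta3^pW\|f\|^p$. Fix $\epsilon$ so that this is at most $\frac18W\|f\|^p$.

### Step 2. Reduction to the flat part of $f$

Let $x$ be good. Sort the points $y$ in (9) by the ordering of the three numbers $y_i-x_i$, and by the powers of two $r\le\ell$ for which
$$\min_i(y_i-x_i)\in[4r,8r),\qquad\max_i(y_i-x_i)\in[4\ell,8\ell).$$
There are $O(\log(1/\epsilon))$ possible values of $r$. Also $\ell\le h/2$, so the possible values of $\ell^3$ sum to at most $h^3$. Hence some class has mass at least $2c\ell^3$, where $c=c(\epsilon)>0$. The six orderings are treated alike, and we consider $y_1-x_1\le y_2-x_2\le y_3-x_3$.

A *pair* $\nu=(D,Q)$ consists of dyadic cubes $D\subset Q$. Denote their lower corners by $a,b$ and their sides by $r,\ell$. Put
$$R_\nu=[a_1+4r,\,a_1+9r)\times[a_2+4r,\,b_2+9\ell)\times[b_3+4\ell,\,b_3+9\ell).$$
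We have shown that $x\in D$ for some pair with $\mu(R_\nu)\ge2c\ell^3$.

The box $R_\nu$ lies in $b+[0,9\ell)^3$. It is a union of dyadic cubes $P$ of side $r$. For every $x\in D$, both $P$ and $P-2r\mathbf e$ lie in $Q^+_{x,9\ell}$. For a large constant $L$ define
$$S_\nu=\bigcup_P\{y\in P:f(y)\le L\langle f\rangle_P\}.$$
Call $\nu$ *admissible* if $\mu(S_\nu)\ge c\ell^3$ and $D$ contains a point where $M^+f\le2$.

Suppose that $M^+f(x)\le2$ and that the pair found for $x$ is not admissible. Then $\mu(R_\nu\setminus S_\nu)>c\ell^3$. Let $g=(Nf^s)^{1/s}$, with $s$ from Lemma 4. Since $|P\setminus S_\nu|\le|P|/L$,
$$\mu(P\setminus S_\nu)\le L^{-1/s'}|P|\langle f^s\rangle_P^{1/s}\le L^{-1/s'}\int_{P-2r\mathbf e}g .$$
Summing over $P$ gives $M^+g(x)>9^{-3}cL^{1/s'}$. By Lemma 4(b), we can fix $L$ so that the set where this holds has $w$-measure at most $\frac18W\|f\|^p$. This set is the same for all six orderings.

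To prove (8), it remains to show that for every finite family of admissible pairs,
$$w\Big(\bigcup D\Big)\le C\|f\|^p. \tag{10}$$
From now on constants may depend on $c$ and $L$, which do not depend on $W$.

### Step 3. Selection

Put $z_\nu=(a_1+r,\,a_2+r,\,b_3+\ell)$ and $H_\nu=Q^-_{z_\nu,\ell}$. Then $D\subset H_\nu\subset3Q$. List the pairs by decreasing $\ell$, and for equal $\ell$ by decreasing $a_2$. Keep a pair unless its cube $D$ lies in $H_{\nu'}$ for a pair $\nu'$ already kept. Then:

- **(i)** The cubes $H_\nu$ of the kept pairs cover $\bigcup D$.
- **(ii)** A kept pair is determined by $Q$ and the interval $[a_1,a_1+r)$. Indeed, once one pair with these data is kept, all later ones are discarded.
- **(iii)** The cubes $Q$ that occur in kept pairs form a $C$-packed family, by Lemma 2(a).

From now on we consider only kept pairs. For a small constant $\kappa>0$ we shall find disjoint sets $E_\nu\subset R_\nu$ with $\mu(E_\nu)=\kappa\ell^3$. Since $R_\nu\subset Q^+_{z_\nu,9\ell}$, (4) then gives $w(H_\nu)\le C\kappa^{-p}\int_{E_\nu}f^pw$. Summing over $\nu$ proves (10).

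### Step 4. Construction of the sets $E_\nu$

In this step the constants $C$ are independent of $\kappa$. Admissibility gives $\mu(R_\nu)\le2(9\ell)^3$. So by the definition of $S_\nu$, every measurable set $U$ satisfies
$$\mu(S_\nu\cap U)\le C\ell^3\max_P\frac{|U\cap P|}{|P|}, \tag{11}$$
where $P$ runs over the dyadic cubes of side $r$ in $R_\nu$.

Cut $S_\nu$ by a plane $y_2=\text{const}$ into a lower part $S_\nu^-$ and an upper part $S_\nu^+$ of equal $\mu$-mass. Each has mass at least $c\ell^3/2$.

**Claim.** *Fix $Q$ and $\rho>0$. The union of the sets $S_\nu^-$, over pairs $(D,Q)$ with $r\le\rho$, meets each line parallel to the first axis in a set of length at most $C\rho$.*

To prove this, consider the pairs whose set $S_\nu^-$ meets a given line. Choose a maximal subfamily $\nu_1,\dots,\nu_k$ whose intervals $[a_1+4r,a_1+9r)$ are disjoint, numbered from left to right. The length in question is at most $15k\rho$, and the sets $S_{\nu_i}^+$ are disjoint.

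Take $x$ in the small cube of $\nu_1$ with $M^+f(x)\le2$. Every $y\in S^+_{\nu_i}$ has $y_1>x_1$ and $y_3>x_3$. Also $y_2$ is at least the second coordinate of the line, because the line meets $S_{\nu_i}^-$. That coordinate exceeds $x_2$, because the line meets $R_{\nu_1}$. Hence all the sets $S^+_{\nu_i}$ lie in $Q^+_{x,9\ell}$, and $kc\ell^3/2\le2(9\ell)^3$. So $k\le C$, which proves the claim.

Now choose the sets $E_\nu\subset S_\nu^-$ in order of increasing $\ell$. Fix $\nu=(D,Q)$, with sides $r,\ell$. Suppose that $E_{\nu'}$ has been chosen for every earlier pair $\nu'=(D',Q')$, whose sides satisfy $r'\le\ell'\le\ell$. We estimate how much of the mass of $S_\nu$ these sets use. Put $\theta=\kappa^{1/2}$ and
$$\rho(\ell')=\begin{cases}\theta\ell',&\ell'<r,\\ \theta r(\ell'/\ell)^{1/2},&r\le\ell'\le\ell.\end{cases}$$
There are three kinds of earlier pairs.

*Pairs with $r'\le\rho(\ell')$.* Let $U$ be the union of their sets $E_{\nu'}$, and let $P$ be a dyadic cube of side $r$. If $\ell'<r$, the claim shows that each $Q'$ contributes volume at most $C\theta|Q'|$ to $U$. Only cubes $Q'\subset CP$ contribute to $U\cap P$. By (iii) their total contribution is at most $C\theta|P|$.

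For each $\ell'\ge r$, only $O(1)$ cubes $Q'$ contribute to $U\cap P$. By the claim each contributes at most $C\rho(\ell')r^2$, and the sum over $\ell'$ is again at most $C\theta|P|$. By (11),
$$\mu(S_\nu\cap U)\le C\theta\ell^3.$$

*Pairs with $r'>\rho(\ell')$ and $\ell'<r$.* By (ii), each $Q'$ belongs to at most $2/\theta$ such pairs, and each pair uses mass $\kappa|Q'|$. Only cubes $Q'\subset CQ$ matter. By (iii), the mass used is at most $C\kappa\theta^{-1}\ell^3=C\theta\ell^3$.

*Pairs with $r'>\rho(\ell')$ and $\ell'\ge r$.* The box $R_\nu$ has thickness $5r\le5\ell'$, so at most $C(\ell/\ell')^2$ cubes $Q'$ of side $\ell'$ matter. Fix one. By (ii), for each $r'$ at most $C(1+r/r')$ of its pairs have $R_{\nu'}\cap R_\nu\ne\emptyset$.

Those with $\rho(\ell')<r'\le r$ number at most $Cr/\rho(\ell')$. They use mass at most $C\theta(\ell/\ell')^{1/2}\ell'^3$.

For $r'>r$, apply (11) to $\nu'$ with $U=R_\nu$:
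$$\mu(E_{\nu'}\cap R_\nu)\le\min(\kappa,\,Cr/r')\,\ell'^3\le C\theta(r/r')^{1/2}\ell'^3 .$$
These terms sum to at most $C\theta\ell'^3$. So all the pairs of the third kind use mass at most
$$C\theta\sum_{\ell'\le\ell}(\ell/\ell')^{5/2}\,\ell'^3\le C\theta\ell^3.$$

Altogether, the unused part of $S_\nu^-$ has mass at least $(c/2-C\kappa^{1/2})\ell^3$. This exceeds $\kappa\ell^3$ when $\kappa$ is a small enough constant. Since $\mu$ has no atoms, $E_\nu$ can be chosen. This proves (10), hence (8) and Theorem C(1). ∎

## 6. The counterexamples in Theorem C

### 6.1. Failure of strong type for $d\ge2$

Let $\rho(x)=1+|x|$ and
$$w(x)=\begin{cases}\rho(x)^{d(p-1)+1},&x_d>0,\\ 1,&x_d\le0.\end{cases}$$
We check the $A_p^+$ condition at a vertex $z$ and side $h$.

If $z_d\le0$, then $w=1$ on $Q^-_{z,h}$ and $\sigma\le1$ everywhere. If $z_d>0$ and $h\le\rho(z)/(2\sqrt d)$, then $\rho$ is comparable to $\rho(z)$ on both cubes, so $\sup_{Q^-_{z,h}}w\le C\inf_{Q^+_{z,h}}w$.

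In the remaining case $h\ge1/(2\sqrt d)$ and $\rho\le Ch$ on $Q^-_{z,h}$. The part of this cube in $\{x_d>0\}$ has measure at most $z_dh^{d-1}$. Therefore
$$w(Q^-_{z,h})\le C(1+z_d)h^{dp},\qquad \sigma(Q^+_{z,h})\le\int_{|y|\ge z_d}\rho^{-d-\frac1{p-1}}\le C(1+z_d)^{-\frac1{p-1}} .$$
So $w\in A_p^+$.

Let $f=\chi_{[0,1]^d}$. On the set $S=\{x_1,\dots,x_{d-1}\le0,\ 0<x_d<1/2\}$ we have $M^+f\ge\frac12\rho^{-d}$. Hence
$$\int(M^+f)^pw\ge2^{-p}\int_S\rho^{-(d-1)}=\infty .$$
By Theorem D, $w\notin A_r^+$ for every $r<p$. This proves Theorem C(3). ∎

### 6.2. Failure of weak type for $d\ge4$

Sawyer [S1] showed that a Muckenhoupt-type condition does not control the two-weight Hardy operator in the plane. Wang [Wa] used this for his two-weight counterexample, and the first step below is a continuous form of his example. The new step joins the two weights into one by means of a thin fourth direction.

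**Two planar weights.** On $[0,1]^2$ let $s=s(x)=x_1+x_2-1$. For $0<\tau<1/100$ put
$$v=(\tau+|s|)^{-p'-1},\qquad u=\tau^{-1}(1-|s|/\tau)_++\Big(\int_{[0,1]^2} v\Big)^{1-p}.$$
These functions are positive and Lipschitz. We claim that
$$u(\{x\le z\})\,v(\{y\ge z\})^{p-1}\le C_p\qquad(z\in[0,1]^2). \tag{12}$$
The constant term of $u$ contributes at most $1$. The first term has no mass on $\{x\le z\}$ if $s(z)\le-\tau$. Otherwise its mass there is at most $\tau+|s(z)|$, while
$$v(\{y\ge z\})\le\int_0^\infty t\,(\tau+|s(z)+t|)^{-p'-1}dt\le C_p(\tau+|s(z)|)^{1-p'}.$$
This proves (12).

Let $\Lambda=\log(1/(8\tau))$, $g=s^{-2}\chi_{\{2\tau\le s\le1/4\}}$ and $E=\{|s|\le\tau,\ 1/3\le x_1\le2/3\}$. Direct integration gives
$$\int g^pv^{1-p}\le C_p\Lambda,\qquad u(E)\ge\tfrac13,\qquad\int_{y\ge x}g=\int_{2\tau}^{1/4}\frac{t-s(x)}{t^2}\,dt\ge\frac\Lambda2\quad(x\in E). \tag{13}$$

**One weight on a thin box.** Let $B=[0,1]^3\times[0,\eta]$. Let $\phi=\phi(x_3)$ equal $0$ on $[0,1/3]$, equal $1$ on $[2/3,1]$, and be linear in between. On $B$ define
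$$w=u^{1-\phi}\,(\eta^pv^{1-p})^{\phi}.$$
We claim that if $\eta$ is small enough in terms of $\tau$, then
$$h^{-4p}\,w(Q^-_{z,h}\cap B)\,\sigma(Q^+_{z,h}\cap B)^{p-1}\le C_p\qquad(z\in B,\ h>0). \tag{14}$$
For small $\eta$, the function $\log w$ has Lipschitz constant at most $4p\log(1/\eta)$ in the maximum norm. So the left side of (14) is at most $(\min(1,\eta/h)\,\eta^{-8h})^p$. For small $\eta$ this is at most $2$ when $h\le\sqrt\eta$. It is at most $1$ when $\sqrt\eta<h\le1/16$.

For $h>1/16$, integrate out $x_4$. The left side of (14) is then at most
$$16^{4p}\Big(\int_{x\le z}w\Big)\Big(\int_{y\ge z}\eta^{p'}\sigma\Big)^{p-1},$$
with both integrals taken in $[0,1]^3$. As $\eta\to0$ we have $w\to u\chi_{\{\phi=0\}}$ and $\eta^{p'}\sigma\to v\chi_{\{\phi=1\}}$ in $L^1([0,1]^3)$. So (14) follows from (12).

Now take
$$f=\eta^{-1}g(x_1,x_2)\,\chi_{[2/3,1]}(x_3)\,\chi_{[\eta/2,\eta]}(x_4).$$
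By (13), $\int f^pw\le C_p\eta\Lambda$. Also $\mathcal A_1f\ge\Lambda/12$ on $E\times[0,1/3]\times[0,\eta/2]$, a set of $w$-measure at least $\eta/18$. So for any extension of $w$ to $\mathbb R^4$, the weak $(p,p)$ norm of $\mathcal A_1$ is at least $c_p\Lambda^{1/p'}$.

**A single weight.** Carry out this construction for a sequence $\tau_n\to0$. Translate the $n$-th box by $2n\mathbf e$ and call it $B_n$. Multiply the weights by constants so that $m_n\le w\le m_{n+1}$ on $B_n$, for some increasing positive sequence $(m_n)$. This changes neither (14) nor the lower bound for the weak norm.

Let $O_n=\{x\ge2n\mathbf e\}$. Put $w=m_1$ outside $O_1$, and $w=m_{n+1}$ on $O_n\setminus(O_{n+1}\cup B_n)$. Then $x\le y$ implies $w(x)\le w(y)$, unless $x$ and $y$ lie in the same box $B_n$. In that case every point between them lies in $B_n$ too.

Given $z$ and $h$, split each of $Q^\pm_{z,h}$ into its part in the box containing $z$, if there is one, and the rest. This gives four products of the form $h^{-4p}w(\cdot)\sigma(\cdot)^{p-1}$. One is bounded by (14), and the other three are at most $1$ by monotonicity. Hence $w\in A_p^+(\mathbb R^4)$. Since $\tau_n\to0$, the weak norm of $\mathcal A_1$ is infinite.

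For $d>4$, let $w$ be independent of the extra variables, which leaves $[w]_p$ unchanged. Test on $f\otimes\chi_{[0,2]^{d-4}}$. This proves Theorem C(2). ∎
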